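\documentclass[11pt, a4paper, reqno]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newcommand\PP{\mathbb{P}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\Ad{\mathbb{A}}
\newcommand\cV{\mathcal{V}}
\newcommand\cW{\mathcal{W}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\cL{\mathcal{L}}
\newcommand\cE{\mathcal{E}}
\newcommand\ba{\mathbf{a}}
\newcommand\bh{\mathbf{h}}
\newcommand\eps{\varepsilon}
\newcommand\dd{\,\mathrm{d}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\disc}{disc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Two families of Fano threefolds]{Manin's conjecture for two families of Fano threefolds}
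\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Manin's conjecture over $\QQ$, with Peyre's constant and equidistribution, for all split smooth Fano threefolds in the families 3-12 and 3-13 of Mori and Mukai. Their general members are not equivariant compactifications of any homogeneous space. For the first family a Zariski dense thin set must be removed, and we give a member on which this set changes the order of growth.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns rational points on Fano varieties that have too few automorphisms for harmonic analysis to apply. For a Fano variety of Picard number $\rho$, Manin's conjecture \cite{FMT} predicts that the number of rational points of anticanonical height at most $B$ is asymptotic to $cB(\log B)^{\rho-1}$, with a constant $c$ defined by Peyre \cite{Pey95}. Originally a proper closed subset was to be discarded. After the examples of Batyrev and Tschinkel \cite{BT96}, one discards a thin set \cite{Pey03}.

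Harmonic analysis proves the conjecture for toric varieties \cite{BT98}, for equivariant compactifications of vector groups \cite{CLT} and, under a normal crossings condition, for those of all connected solvable groups \cite{TTT}. Derenthal and Loughran \cite{DL} completed the list of del Pezzo surfaces on which a two-dimensional group has a dense orbit, and the list is short. Among smooth Fano threefolds a dense orbit is again the exception \cite{CPS}. Several spherical threefolds are treated in \cite{BBDG}, but without a dense orbit few asymptotic formulae are available. The closest to our work is that of Bonolis, Browning and Huang \cite{BBH}, for certain hypersurfaces of bidegree $(1,2)$ in $\PP^1\times\PP^3$.

We consider two types of threefolds $X$ over $\QQ$, each with a thin set $\cZ\subset X(\QQ)$.

\smallskip
\emph{Type I.} Let $C\subset\PP^3$ be the twisted cubic parametrised by
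$\nu(r)=(r_0^3,r_0^2r_1,r_0r_1^2,r_1^3)$, and let $L$ be a line disjoint from $C$. Let $f_1,f_2$ be a basis of the integral linear forms vanishing on $L$. Put $f_t=t_1f_1+t_2f_2$ and $F_t(r)=f_t(\nu(r))$. The blow-up $X$ of $\PP^3$ along $C\cup L$ is given in $\PP^1\times\PP^2\times\PP^3$, with coordinates $(t,u,x)$, by
\[
u_0x_0+u_1x_1+u_2x_2=u_0x_1+u_1x_2+u_2x_3=f_t(x)=0 .
\]
The set $\cZ$ consists of the points for which $x\in L$ or the binary cubic form $F_t$ is reducible over $\QQ$.

\smallskip
\emph{Type II.} Here $X\subset(\PP^2)^3$ is a smooth complete intersection
\[
x^TA_1y=y^TA_2z=z^TA_3x=0 .
\]
The set $\cZ$ consists of the points on the exceptional divisors of the three birational projections of $X$ into $\PP^2\times\PP^2$.

\smallskip
These are the split members of the families 3-12 and 3-13 of \cite{MM} (see also \cite{CCGK}). Each family has one modulus. The Picard number is three and $-K_X=\mathcal O(1,1,1)$. A general threefold of type I has finite automorphism group, and that of a general threefold of type II is one-dimensional \cite{CPS}.

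\begin{theorem}\label{thm:main}
Let $X$ be of type I or II. Let $H$ be the height and $\omega$ the Tamagawa measure on $X(\Ad)$ attached to any adelic metric on $-K_X$. Then for every continuous function $\varphi$ on $X(\Ad)$,
\[
\sum_{\substack{P\in X(\QQ)\setminus\cZ\\ H(P)\le B}}\varphi(P)=\Big(\frac18\int_{X(\Ad)}\varphi\dd\omega+o(1)\Big)B(\log B)^2
\qquad(B\to\infty).
\]
In particular, Manin's conjecture holds for $X$, with Peyre's constant.
\end{theorem}

For type I, no closed subset can take the place of $\cZ$.

\begin{theorem}\label{thm:thin}
Let $X$ be of type I, and let $N^\circ(B)$ be the number of rational points of height at most $B$ on a dense open subset $X^\circ\subset X$. Then
\[
\liminf_{B\to\infty}\frac{N^\circ(B)}{B(\log B)^2}>\frac{\omega(X(\Ad))}8 .
\]
If $L$ is the line $x_0-3x_2-x_3=x_1+x_2=0$, then $N^\circ(B)\gg B(\log B)^3$.
\end{theorem}

We count points for which all three heights are prescribed, as proposed by Peyre \cite{Pey21}; our formulation follows \cite{TTT}. Dividing a count between complementary fibrations is a familiar device \cite{BB,BHB,BBH}. For type II we use three conic bundles. For type I we use one conic bundle and the fibration over $\PP^1$, whose smooth fibres are equivariant compactifications of two-dimensional tori. The ranges in which these two fibrations can be used only touch, and the second leads to lattices of rank three, which may be very skew. The main step is Lemma~\ref{lem:short}, which controls this skewness by counting short vectors as rational points on the \emph{other} fibration. The one deep input is the subconvexity bound for cubic fields \cite{DFI,BHM}. The method needs fibrations whose ranges cover all heights, and it does not settle the del Pezzo surfaces of low degree that remain open.

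Section~\ref{sec:geometry} describes the geometry, and Section~\ref{sec:lattices} collects facts on lattices and cubic congruences. Upper bounds are proved in Section~\ref{sec:upper}. In Section~\ref{sec:asymptotic} we obtain the asymptotic formulae and deduce both theorems. Rational points of projective spaces are represented by primitive integral vectors, and $|\cdot|$ is the Euclidean norm. Implied constants may depend on $X$, on the metrics, on fixed test functions and on $\eps$.

\section{Generalities on the threefolds}\label{sec:geometry}

\subsection{Conic bundles}
For type II the matrices $A_i$ are invertible. Indeed, if $x^TA_1=0$ and $A_1y=0$, any $z$ solving the other two equations gives a singular point.

\begin{definition}
A \emph{conic structure} on $X$ is a labelling $(u,v,w)$ of the three coordinate vectors. For type I we require $u$ to be the coordinate on $\PP^2$.
\end{definition}

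When working with a given conic structure of type II, we change $v$ and $w$ linearly so that the equations involving $u$ become $u\cdot v=u\cdot w=0$. This changes heights by bounded factors. For both types, $X$ is then cut out in $\PP(\cV)\times_{\PP^2}\PP(\cW)$ by one integral bilinear form $\beta(v,w)$. Here $\PP(\cdot)$ denotes the bundle of lines, and $\cV,\cW$ are rank two subbundles of trivial bundles on $\PP^2_\ZZ$, of degrees $-a$ and $a-2$ for some $a\in\{0,1,2\}$. Let $\beta_u$ be the restriction of $\beta$ to $\cV_u\times\cW_u$. Its determinant is an integral quadratic form $q(u)$.

\begin{lemma}\label{lem:conic}
The form $\beta_u$ is non-zero for all $u\in\PP^2(\mathbb C)$, and $q$ is non-degenerate. The maps $X\to\PP(\cV)$ and $X\to\PP(\cW)$ are blow-ups of smooth curves isomorphic to the conic $q=0$. Their exceptional divisors have classes
\[
E=(2-a)H_u+H_v-H_w,\qquad E'=aH_u+H_w-H_v,
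\]
where the hyperplane classes $H_u,H_v,H_w$ form a basis of $\Pic X$.
\end{lemma}

\begin{proof}
For type I, the first two equations define a line meeting $C$, and $\beta_u=0$ would mean that this line is $L$. For type II, a non-degenerate bilinear form in three variables cannot vanish on a pair of planes. So locally on $\PP^2$ we may write $\beta=v_1w_1+qv_2w_2$. As $X$ is smooth, $q=0$ is a smooth curve. Moreover $X\to\PP(\cV)$ is the blow-up of the zero locus $v_1=q=0$ of $\beta(v,\cdot)$. The classes follow, since $w$ spans the kernel of $\beta(v,\cdot)$.
\end{proof}

For type I put
\[
h(x)=(x_1x_3-x_2^2,\ x_1x_2-x_0x_3,\ x_0x_2-x_1^2).
\]
These forms define $C\cong\PP^1_\ZZ$ over $\ZZ$, and $u$ is proportional to $h(x)$. The divisor $E_C$ over $C$ has class $2H_x-H_u$. We have $q(u)=0$ if and only if $u_0r_0^2+u_1r_0r_1+u_2r_1^2$ divides some $F_{t'}$. In that case $f_{t'}(x)=0$, so $t'=t$ or $x\in L$. Hence $\cZ$ contains the rational points of $E$, $E'$ and $E_C$. For both types, $q(u)\ne0$ on $X(\QQ)\setminus\cZ$.

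\subsection{The constant}
For $\ba\in\Pic(X)^\vee_\RR$ put $\kappa(\ba)=\langle-K_X,\ba\rangle$, and normalise $\mathrm d\ba$ by the dual lattice. Peyre's factor $\alpha(X)$ is the area, for $\mathrm d\ba/\mathrm d\kappa$, of the slice $\kappa=1$ of the dual of the effective cone. As $X$ is rational with trivial Galois action on its Picard group, Peyre's constant is $\alpha(X)\omega(X(\Ad))$.

\begin{lemma}\label{lem:cone}
The effective cone is generated by $E,E',E_C,H_t$ for type I, and by the three exceptional divisors for type II. In both cases $\alpha(X)=1/8$.
\end{lemma}

\begin{proof}
For type I the listed classes are $H_x-H_t$, $H_t+2H_u-H_x$, $2H_x-H_u$ and $H_t$. In the coordinates $(t,u,x)$, the dual of the cone they span has rays $(1,0,1)$, $(1,2,1)$, $(0,2,1)$, $(0,1,2)$. These are classes of covering families of curves: the fibres over $\PP^2$, the lines in $\PP^3$, and the lines in the two plane models of a fibre over $\PP^1$. So the cone is as claimed. The slice is the quadrilateral with vertices $(\frac12,0),(\frac14,\frac12),(0,\frac23),(0,\frac13)$, of area $1/8$. For type II the rays $(0,1,1),(1,0,1),(1,1,0)$ are the fibres of the three conic bundles, and the slice is a triangle of area $1/8$.
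\end{proof}

\section{Lattices and cubic congruences}\label{sec:lattices}

\subsection{Lattice points}
Let $\Lambda$ be a lattice in a normed space of dimension $k\in\{2,3\}$, with successive minima $\lambda_i$. Let $\mathcal B_R$ be the ball of radius $R$, and put
\[
\cE(\Lambda,R)=\sum_{j=0}^{k-1}\frac{R^j}{\lambda_1\cdots\lambda_j}.
\]
Using a reduced basis and Minkowski's second theorem, one has
\begin{equation}\label{eq:all}
\#(\Lambda\cap\mathcal B_R)\ll\vol(\mathcal B_R)/\det\Lambda+\cE(\Lambda,R).
\end{equation}
The number of primitive vectors in $\mathcal B_R$ is
\begin{equation}\label{eq:prim}
\ll 1+R^2/(\lambda_1\lambda_2)+\vol(\mathcal B_R)/\det\Lambda,
\end{equation}
where the middle term may be omitted if $k=2$ (cf.\ \cite[Lemma~2]{HB}). The implied constants are absolute.

\begin{lemma}\label{lem:lattice}
Let $\Lambda_0$ be a Euclidean lattice of rank $k$ with first minimum at least $1$. Let $\gamma\in\PP(\Lambda_0/n\Lambda_0)$, and let $\Lambda_\gamma\subset\Lambda_0$ be the preimage of the line $\gamma$. Let $F$ be a smooth function with $F(0)=0$ whose support, values and gradient are $O(1)$. Then for $R\ge1$,
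\[
\sum_{\substack{v\in\Lambda_\gamma\\ v\text{ primitive in }\Lambda_0}}F(v/R)=\frac{R^k\int F}{\zeta(k)\det\Lambda_0\,\#\PP^{k-1}(\ZZ/n)}+O\big((nR)^\eps\cE(\Lambda_\gamma,R)\big).
\]
\end{lemma}

\begin{proof}
The sum of $F(v/R)$ over any lattice $\Lambda$ is $R^k\int F/\det\Lambda+O(\cE(\Lambda,R))$. By M\"obius inversion, our sum is the combination with coefficients $\mu(g_0g_1)$ of the sums over $g_1(\Lambda_\gamma\cap g_0\Lambda_0)$, where $g_0\mid n$, $(g_1,n)=1$ and $g_1\ll R/\lambda_1(\Lambda_\gamma)$. This lattice has index $n^{k-1}g_0g_1^k$ in $\Lambda_0$, and its error term is $O(1+\cE(\Lambda_\gamma,R)/g_1)$. Extending the main terms to all $g_1$ costs $O(1+R/\lambda_1(\Lambda_\gamma))$.
\end{proof}

\subsection{Roots of the forms $F_t$}
Let $X$ be of type I. For primitive $t$ the form $F_t$ is primitive. Let $\rho_t(n)$ be its number of roots in $\PP^1(\ZZ/n)$. We have $\rho_t(p)\le3$ and $\rho_t(p^2)\le 3p$, and $\rho_t(p^j)\ll p^{2j/3}$ by \cite{Kon}. Hence, uniformly in $t$,
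\begin{equation}\label{eq:rho}
\rho_t(n)\ll n^{3/4},\qquad \sum_{n\le N}\rho_t(n)\ll N^{1+\eps}.
\end{equation}
Call $t$ \emph{irreducible} if $F_t$ is irreducible over $\QQ$. The reducible $t$ form the image of $\PP^1(\QQ)$ under a morphism of degree three, so $O(T^{2/3})$ of them have $|t|\le T$. From now on $\delta=1/2000$.

\begin{lemma}\label{lem:sub}
Fix an integer $Q\geq 1$ and $\Phi\in C_c^\infty(0,\infty)$. Let $t$ be irreducible, and let $b(n)=\prod_pb_p(\operatorname{ord}_p n)$ with $0\le b_p(j)\le\rho_t(p^j)$. Suppose that $b_p(0)=1+O(p^{-2})$ and $b_p(1)=\rho_t(p)+O(p^{-1})$ for $p\nmid Q\disc F_t$. Then there is a number $c$ independent of $N$ such that
\[
\frac1N\sum_nb(n)\Phi(n/N)=c+O(|t|^{-\delta})\qquad\text{for } N\gg|t|^{2-\delta}.
\]
\end{lemma}

\begin{proof}
Let $K$ be the cubic field defined by $F_t$, so that $\disc K\ll|t|^4$. Comparing Euler factors, $\sum b(n)n^{-s}$ is the product of $\zeta_K(s)$ and a function that is holomorphic and $O(|t|^\eps)$ for $\Re s\ge3/4$. By \cite[Corollary~2]{BHM}, every cubic field satisfies
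\[
\zeta_K(s)\ll|s|^{O(1)}|\disc K|^{1/4-1/1889}\qquad(\Re s=1/2).
\]
Convexity gives $\zeta_K(s)\ll|s|^{O(1)}|t|^{1/2-2/1889+\eps}$ on $\Re s=3/4$. Mellin inversion and a shift to this line leave an error $(|t|^2/N)^{1/4}|t|^{-2/1889+\eps}\ll|t|^{-\delta}$.
\end{proof}

\begin{lemma}\label{lem:roots}
For all $T,N\ge1$ we have
\[
\sum_{\substack{T\le|t|<2T\\ t\text{ irreducible}}}\ \sum_{n\le N}\rho_t(n)\ll T^2N.
\]
\end{lemma}

\begin{proof}
The resultant of $f_1\circ\nu$ and $f_2\circ\nu$ is non-zero. So each $r\in\PP^1(\ZZ/n)$ is a root for only $O(1)$ classes $t\in\PP^1(\ZZ/n)$. By \eqref{eq:prim} the sum is
\[
\ll\sum_{n\le N}\#\PP^1(\ZZ/n)(1+T^2/n)\ll N^2+T^2N,
\]
which suffices for $N\ll T^2$. For a larger dyadic range of $n$, take $b=\rho_t$ and a smooth majorant $\Phi$ in Lemma~\ref{lem:sub}, and compare with the range $n\asymp T^2$.
\end{proof}

\section{Upper bounds}\label{sec:upper}

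\subsection{The conic bundle}
Fix a conic structure. The \emph{box} $(U,V,W)$ is the set of rational points with $|u|\asymp U$, $|v|\asymp V$, $|w|\asymp W$. To it we attach
\begin{equation}\label{eq:box}
B=UVW,\qquad \xi=\frac{U^3}{B},\qquad D=\frac{U^{2-a}V}{W},\qquad D'=\frac{U^aW}{V}.
\end{equation}
Note that $DD'=U^2$.

The lattices of integral vectors in $\cV_u$ and $\cW_u$ have determinants $\asymp U^a$ and $\asymp U^{2-a}$. As $\beta_u$ never vanishes, it has bounded content on these lattices and real norm $\asymp1$. For a point with $q(u)\neq0$, let $d$ and $d'$ be the contents of $\beta(v,\cdot)$ and $\beta(\cdot,w)$. Extending $v$ and $w$ to bases, we find
\begin{equation}\label{eq:dd}
dd'=|q(u)|,\qquad \|\beta(v,\cdot)\|\asymp\frac{dW}{U^{2-a}}=\frac{dV}{D}.
\end{equation}
In particular $d\ll D$, and similarly $d'\ll D'$.

\begin{proposition}\label{prop:conic}
For $\sigma\ll1$, the number of points in the box with $0<|q(u)|\le\sigma U^2$ is
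\[
\ll B(1+\xi)\big(\sigma^{1/2}+\min(D,D')/U\big).
\]
In particular, the box contains $O(B(1+\xi))$ points with $q(u)\ne0$.
\end{proposition}

\begin{proof}
By symmetry we may assume $D\le D'$, so $D\le U$. Fix $u$ and $d$. Then $v$ lies in a rank two lattice of determinant $\gg dU^a$ and, by \eqref{eq:dd}, in a symmetric convex region of area $\ll V^2d/D$. By \eqref{eq:prim} there are $O(1+\xi^{-1})$ choices for $v$, and $v$ determines $w$.

It remains to count the pairs $(u,d)$. They satisfy $d\ll D$, $d\mid q(u)$ and
\[
|q(u)|\ll U^2\min(\sigma,d/D)\le U^2(\sigma d/D)^{1/2}.
\]
Let $\varrho(d)$ be the number of zeros of $q$ in $(\ZZ/d)^3$. As $q$ is non-degenerate, $\sum_{d\le y}\varrho(d)/d^2\ll y$, and the set $|u|\ll U$, $|q(u)|\le sU^2$ has volume $O(sU^3)$. Covering by cubes of side $d$, the number of pairs is
\[
\ll U^3\sum_{d\ll D}\frac{\varrho(d)}{d^3}\Big(\Big(\frac{\sigma d}{D}\Big)^{1/2}+\frac dU\Big)\ll U^3\Big(\sigma^{1/2}+\frac DU\Big).\qedhere
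\]
\end{proof}

\subsection{The fibration in toric surfaces}
Let $X$ be of type I. For primitive $x\notin C$ put
\[
n(x)=\gcd h(x),\qquad j(x)=|x|^2/|h(x)|\ge1 .
\]
Then $n(x)j(x)=|x|^2/|u|$, and $1/j(x)$ is comparable to the distance from $x$ to $C(\RR)$ in $\PP^3(\RR)$. For each power of two $J\geq 1$, fix a set $\Theta_J$ of $J$ equally spaced points of $\PP^1(\RR)$, represented by unit vectors.

\begin{definition}
A \emph{tube of level $(T,M)$} is a tuple $(t,n,r,J,\theta)$ such that
\begin{itemize}
\item $t$ is irreducible, $T\le|t|<2T$ and $M\le nJ<2M$,
\item $r\in\PP^1(\ZZ/n)$ is a root of $F_t$,
\item $\theta\in\Theta_J$ and $|F_t(\theta)|\le c_0T/J$, where $c_0$ is a large constant.
\end{itemize}
Its lattice is $\{x\in\ZZ\nu(r)+n\ZZ^4:f_t(x)=0\}$, with the norm
\[
\|x\|=\max\big(|x|,\ J\dist(x,\RR\nu(\theta))\big).
\]
\end{definition}

This lattice has Euclidean determinant $\asymp n^2T$, and the ball of radius $R$ has volume $\ll R^3/J^2$. A point $(t,u,x)\notin\cZ$ lies in the lattice of a tube with $n=n(x)$ and $J\le j(x)<2J$, and there $\|x\|\ll|x|$.

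The set where $|F_t(\theta)|\le c_0T/J$ is a union of $O(1)$ intervals of length $O(J^{-1/3})$, so it contains $O(J^{2/3})$ points of $\Theta_J$. Lemma~\ref{lem:roots} therefore gives
\begin{equation}\label{eq:tubes}
\#\{\text{tubes of level $(T,M)$ with }J\ge J_*\}\ll T^2MJ_*^{-1/3}.
\end{equation}

\begin{lemma}\label{lem:short}
Let $B\geq 16$ and $T,M\le B^{O(1)}$, and put $\cL=\log B\log\log B$. The first minima of the tubes of level $(T,M)$ satisfy
\[
\sum\lambda_1^{-2}\ll T^2M\Big(M^{-2}+\Big(\frac{\cL}{TM^2}\Big)^{2/3}\Big).
\]
\end{lemma}

\begin{proof}
Write a non-zero vector of a tube as $x=gx'$ with $x'$ primitive, and put $n_1=n/(n,g)$. Then $x'\in\ZZ\nu(r)+n_1\ZZ^4$. So $n_1\mid n(x')$, and $x'$ determines $r$ modulo $n_1$. Here $x'\notin C$ because $t$ is irreducible.

Suppose first that $x'\in L$. Since $L\cap C=\emptyset$, we have $n(x')\ll1$ and $\dist(x,\RR\nu(\theta))\gg|x|$. Hence $g\gg n$ and $\|x\|\gg M$. By \eqref{eq:tubes}, the tubes with a shortest vector on $L$ contribute $O(T^2/M)$.

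We claim that for $R^3\le TM^2$, the number of tubes containing a vector $x\notin L$ with $\|x\|\le R$ is
\begin{equation}\label{eq:claim}
\ll \cL TR^3/M .
\end{equation}
This implies the lemma: with $R_0=(TM^2/\cL)^{1/3}$, use \eqref{eq:claim} dyadically for $\lambda_1\le R_0$, and use \eqref{eq:tubes} for $\lambda_1>R_0$.

To prove the claim, note that $x'$ defines a point $(t,u,x')\in X(\QQ)\setminus\cZ$. Write $n=n_1n_2n_3$, where every prime factor of $n_2$ divides $n_1$ and $(n_3,n_1)=1$. Write $g=n_2n_3g'$. Let $i\ge1$ be the power of two with $R/(2i)<|x|\le R/i$, and put $J_0=\min(i,J)$ and $J_1=J/J_0$. The angle between $x$ and the line $\RR\nu(\theta)$ is $O(i/J)$, so $j(x')\gg J_1$. Let $A$ and $G$ be the powers of two with
\[
A\le n_2<2A,\qquad G\le\frac{n(x')j(x')}{n_1J_1}<2G .
\]
Then $1\ll G\le B^{O(1)}$. We fix $A,G,n_3,g',i,J_0$ and count in two steps.

First, the point $(t,u,x')$ satisfies
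\[
|x'|\asymp S'=\frac{R}{An_3g'i},\qquad \frac{|x'|^2}{|u|}\asymp M'=\frac{GM}{An_3J_0}.
\]
It lies in a box whose parameter $\xi$ is $S'^3/(TM'^2)\ll R^3/(TM^2)\le1$. By Proposition~\ref{prop:conic} there are $O(TS'^3/M')$ such points.

Second, fix the point. There are $O(G)$ pairs $(n_1,J_1)$, because $n(x')/n_1\ll G$ and this quotient determines $J_1$ up to $O(1)$ choices. The prime factors of $n_2$ divide $n(x')\le B^{O(1)}$. Replacing these primes by the smallest ones, we see that there are at most $\Psi(2A)$ choices for $n_2$, where $\Psi(y)$ counts the integers up to $y$ with no prime factor above $c_1\log B$. There are then $O(An_3^{3/4})$ choices for $r$, by \eqref{eq:rho}, and $O(J_0)$ choices for $\theta$.

Multiplying, the number of tubes is
\[
\ll\frac{TR^3}{M}\sum_G\ \sum_A\frac{\Psi(2A)}{A}\sum_{n_3,g'}\frac1{n_3^{5/4}g'^3}\sum_{J_0\le i}\frac{J_0^2}{i^3}.
\]
The last two sums converge. The sum over $A$ is $\ll\prod_{p\le c_1\log B}(1-1/p)^{-1}\ll\log\log B$, and there are $O(\log B)$ values of $G$. This proves \eqref{eq:claim}.
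\end{proof}

\begin{proposition}\label{prop:toric}
Consider the box $|t|\asymp T$, $|u|\asymp U$, $|x|\asymp S$, with $B=TUS\ge16$. The number of its points outside $\cZ$ with $j(x)\ge J_*$ is
\[
\ll B\big(J_*^{-1/3}+\xi^{-1}+T/S+\cL^{2/3}\xi^{-1/3}\big).
\]
\end{proposition}

\begin{proof}
Each point is a vector of norm $O(S)$ in a tube with $M\asymp S^2/U$ and $J\ge J_*/2$. Note that $\xi\asymp S^3/(TM^2)$ and $T^2M\asymp B/\xi$. By \eqref{eq:all}, a tube contains $O(\xi+1+S^2\lambda_1^{-2})$ such vectors. Now sum, using \eqref{eq:tubes} and Lemma~\ref{lem:short}.
\end{proof}

Outside $\cZ$ we have $|t|\ll|x|$. So the two propositions show that, for type I, the number of points of a box outside $\cZ$ is
\begin{equation}\label{eq:upper}
\ll B\big(1+\min(\xi,\cL^{2/3}\xi^{-1/3})\big).
\end{equation}
For type II it is $O(B)$, since we may take $u$ to be the shortest of the three vectors. In both cases there are $O(B^{1+\eps})$ points outside $\cZ$ of height at most $B$.

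\subsection{Points of the thin set}
The lattices of a conic bundle also contain points of $\cZ$, for which a crude bound is enough.

\begin{lemma}\label{lem:thin}
Fix a conic structure. Consider the points of $\cZ$ of height at most $B$ with $|u|\asymp U$ and $|q(u)|\gg U^2$. For type I, the number of them with $|t|\ge T$ is
\[
\ll B^\eps\big(BT^{-4/3}+B^{1/3}U^{5/3}\big).
\]
For type II, their number is $\ll B^\eps(U^2+B^{1/2})$.
\end{lemma}

\begin{proof}
For type I take $(v,w)=(x,t)$, and suppose that $|t|\asymp T'$. As $q(u)\ne0$, we have $x\notin L$, so $t$ is reducible. By \eqref{eq:dd} we have $1\le d\ll|x|/T'$. Therefore $T'\ll(B/U)^{1/2}$ and $U^3T'^2/B\ll d'\ll U^2$.

By the definition of $d'$, the form $F_t$ is congruent modulo $d'$ to the product of $u_0r_0^2+u_1r_0r_1+u_2r_1^2$ and a linear form. Thus $u$ lies in one of at most $\rho_t(d')$ lattices $\ZZ u'+d'\ZZ^3$ with $u'$ primitive. Each has determinant $d'^2$, and $\lambda_1\lambda_2\ge d'$ because $d'$ divides all cross products. As $(t,u)$ determines $x$, \eqref{eq:prim} and \eqref{eq:rho} give the bound
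\[
\sum_{t}\sum_{d'}\rho_t(d')\Big(1+\frac{U^2}{d'}+\frac{U^3}{d'^2}\Big)\ll B^\eps T'^{2/3}\Big(U^2+\frac{B}{T'^2}\Big).
\]
Now sum over dyadic $T'\gg T$.

For type II the point lies on the third exceptional divisor. There $v$ lies on a fixed smooth conic, $w$ is a fixed invertible linear function of $v$, and $u\cdot v=0$. There are $O(V)$ choices of $v$ with $|v|\asymp V$, where $V\ll B^{1/2}$. Each gives $O(1+U^2/V)$ choices of $u$.
\end{proof}

\section{Asymptotic formulae}\label{sec:asymptotic}

\subsection{Points with prescribed heights}
Choose adelic metrics on a basis of $\Pic X$. They give a logarithmic height $\bh\colon X(\QQ)\to\Pic(X)^\vee_\RR$, the anticanonical height $H=e^{\kappa(\bh)}$, and the Tamagawa measure $\omega=\omega_\infty\prod_p(1-1/p)^3\omega_p$. Every metric on $-K_X$ arises in this way.

A vector $\ba\in\Pic(X)^\vee_\RR$ determines a box, with $U=e^{\langle H_u,\ba\rangle}$ and so on, and $B=e^{\kappa(\ba)}$. For $0<\eta<1$, call $\ba$ \emph{$\eta$-generic} if the following hold:
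\begin{itemize}
\item its value on each generator in Lemma~\ref{lem:cone} is at least $\eta\log B$;
\item for each conic structure, $|\log\xi|$ and $|\log(D/D')|$ are at least $\eta\log B$.
\end{itemize}

\begin{proposition}\label{prop:box}
Let $\varphi\in C(X(\Ad))$ and $\psi\in C_c(\Pic(X)^\vee_\RR)$. As $B\to\infty$, uniformly for $\eta$-generic $\ba$,
\[
\frac1B\sum_{P\in X(\QQ)\setminus\cZ}\varphi(P)\psi(\bh(P)-\ba)\longrightarrow\int\varphi\dd\omega\int\psi(\mathbf b)e^{\kappa(\mathbf b)}\dd\mathbf b .
\]
\end{proposition}

\begin{proof}
The assertion is the vague convergence of measures on $X(\Ad)\times\Pic(X)_\RR^\vee$. These measures are locally uniformly bounded, by \eqref{eq:upper}. A change of metrics adds a continuous function $\mathbf c$ on $X(\Ad)$ to $\bh$ and multiplies $\omega$ by $e^{-\kappa(\mathbf c)}$. So we may choose the metrics freely. It suffices to treat a sequence of vectors $\ba$ all falling in one of the following cases.

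\smallskip
\emph{Case A: a fixed conic structure has $\xi\le B^{-\eta}$.} For type II this always happens, as the three values of $\xi$ have product $1$. After swapping $v$ and $w$ if necessary, $D\le UB^{-\eta/2}$. Also $B^\eta\le U\le B^{1/3}$. Put $Y=\PP(\cV)$, $z=u$ and $N=D$. Let $\Gamma\subset Y$ be the zero scheme of $\beta(v,\cdot)$, and let $\Omega\subset Y(\RR)$ be the set where $q(u)\ne0$.

\emph{Case B: $X$ is of type I and $\xi\ge B^{\eta}$.} Here $T\ge B^\eta$ and $S/T\ge B^\eta$. Put $Y=\{f_t(x)=0\}\subset\PP^1\times\PP^3$, $(z,v)=(t,x)$ and $N=S^2/U$. Let $\Gamma\subset Y$ be the scheme $h(x)=0$, and let $\Omega=Y(\RR)\setminus\Gamma(\RR)$.

\smallskip
In both cases $Y=\PP(\cV)$ for a subbundle $\cV$ of rank $k=4-m$ of a trivial bundle on $\PP^m_\ZZ$. The threefold $X$ is the blow-up of $Y_\QQ$ along $\Gamma_\QQ$, a smooth curve of genus zero. Let $Z$ and $V$ be the sizes of $z$ and $v$ in the box. For primitive $z$, the integral vectors of $\cV_z$ have determinant $\Delta(z)$, where $\Delta$ is a smooth positive homogeneous function. For $|z|\asymp Z$ we have $Z^{m+1}V^k/\Delta(z)\asymp BN$, and $N\ge B^\eta$.

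For $y\in Y(\ZZ)$ outside $\Gamma$, and for almost all $y\in Y(\widehat\ZZ)$, let $n(y)$ be the largest integer modulo which $y$ lies on $\Gamma$. We use the heights $|z|$ and $|v|$. We metrise the exceptional divisor so that its canonical section $s$ has $\|s(y)\|_p=|n(y)|_p$. Its height is then $n(y)/\|s(y)\|_\infty$.

\smallskip
\emph{Step 1: reduction to a smooth sum.}
By Proposition~\ref{prop:conic} with $\sigma\to0$, or Proposition~\ref{prop:toric} with $J_*\to\infty$, no limit measure gives mass to the points whose real component lies outside $\Omega$. The map $X(\Ad)\to Y(\Ad)$ is a Borel isomorphism over the set of points having no component on $\Gamma$, and this set has full measure for $\omega$. So it suffices to identify the push-forward of a limit measure to $Y(\Ad)\times\Pic(X)^\vee_\RR$. By approximation, it is enough to evaluate
\[
\Sigma=\sum_{\substack{y=(z,v)\notin\cZ\\ y\equiv y_0\bmod Q}}F(z/Z,v/V)\,\Phi(n(y)/N).
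\]
Here $Q\ge1$, $y_0\in Y(\ZZ/Q)$ and $\Phi\in C_c^\infty(0,\infty)$ are fixed. The fixed function $F$ is smooth, even in each variable, and compactly supported on the cone over $\Omega$ in $\{z\ne0,\ v\neq0\}$.

Let $\mathrm dy$ be the uniform probability measure on $Y(\widehat\ZZ)$. Let $\varpi(n)$ be the probability that $n(y)=n$ and $y\equiv y_0\bmod Q$. Put
\[
I(z)=\frac1{2\zeta(k)\Delta(z)}\int_{\cV_z\otimes\RR}F\Big(\frac zZ,\frac vV\Big)\dd v,\qquad
I=\frac1{2\zeta(m+1)}\int I(z)\dd z .
\]
Then $I(z)\ll BN/Z^{m+1}$. We shall prove that
\begin{equation}\label{eq:goal}
\Sigma=I\sum_n\varpi(n)\Phi(n/N)+o(B).
\end{equation}

Let us check that this is the required limit. The Tamagawa measure of $Y$ at the finite places is $\mathrm dy/(\zeta(m+1)\zeta(k))$. At the real place, the measure $\omega_{Y,\infty}\otimes e^{\langle-K_Y,\mathbf b\rangle}\mathrm d\mathbf b$ on $Y(\RR)\times\Pic(Y)^\vee_\RR$ is the image of $\mathrm dz\,\mathrm dv/(4\Delta(z))$. So $I$ is the volume predicted for $Y$. Next,
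\[
\sum_n\varpi(n)n^{2-\tau}=\prod_p\int_{y\equiv y_0}|n(y)|_p^{\tau-2}\dd y_p .
\]
Since $\Gamma$ is smooth with $p+1$ points modulo almost all $p$, this is $\zeta(\tau)$ times a product converging absolutely for $\Re \tau>1/2$. Hence
\begin{equation}\label{eq:euler}
N\sum_n\varpi(n)\Phi(n/N)\longrightarrow\int\Phi(b)\frac{\mathrm db}{b^2}\cdot\prod_p\Big(1-\frac1p\Big)\int_{y\equiv y_0}\|s(y)\|_p^{-1}\dd y_p .
\end{equation}
As we blow up in codimension two, the local Tamagawa measure of $X$ is $\|s\|^{-1}$ times that of $Y$ at every place. If $b'=\log(b/\|s\|_\infty)$ is the third height coordinate, then $\mathrm db/b^2=\|s\|_\infty^{-1}e^{-b'}\mathrm db'$. Thus \eqref{eq:goal} gives exactly the limit in the proposition.

\smallskip
\emph{Step 2: M\"obius inversion.}
In Case A we may add the points of $\cZ$ to $\Sigma$. By Lemma~\ref{lem:thin} they contribute $o(B)$, since $U\le B^{1/3}$ and, for type I, $|t|\gg B^\eta$. In Case B we keep the condition that $t$ is irreducible. Points with $x\in L$ have $n(y)\ll 1$, so they occur in none of the sums below.

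Put $\vartheta=\eta/10$. We write the indicator of $n(y)=n$ as $\sum_{e:\,ne\mid n(y)}\mu(e)$ and discard the terms with $e>B^\vartheta$. These involve only points of height $O(B^{1-\vartheta})$, each with weight $O(B^\eps)$. By \eqref{eq:upper} and Lemma~\ref{lem:thin}, they contribute $o(B)$.

For $\ell=ne$, put $\ell'=\operatorname{lcm}(\ell,Q)$. Let $\Gamma(\ell)$ be the set of $\gamma\in Y(\ZZ/\ell')$ that lie on $\Gamma$ modulo $\ell$ and equal $y_0$ modulo $Q$. We have $\#\Gamma(\ell)\ll\ell^{1+\eps}$. Let $\Gamma_z(\ell)$ be its fibre over $z$.

\smallskip
\emph{Step 3: summation over the fibres.}
We apply Lemma~\ref{lem:lattice} in $\cV_z$ to each $\gamma\in\Gamma_z(\ell)$, and claim that
\begin{equation}\label{eq:fibres}
\Sigma=\sum_zI(z)\sum_n\Phi(n/N)\sum_{e\le B^\vartheta}\mu(e)\frac{\#\Gamma_z(\ell)}{\#\PP^{k-1}(\ZZ/\ell')}+o(B).
\end{equation}

In Case B, each $\Lambda_\gamma$ is contained in the lattice of a tube with $J=1$ and $N\ll M\ll NB^\vartheta$. Each tube occurs $O(B^\eps)$ times. By \eqref{eq:tubes} and Lemma~\ref{lem:short}, the total error is
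\[
\ll B^{1+\vartheta+\eps}\big(\xi^{-1}+T/S+\xi^{-1/3}\big)=o(B).
\]

In Case A, the set $\Gamma_u(\ell)$ has $O(1)$ elements and is empty unless $\ell\mid q(u)$. So each $u$ gives $O(B^\eps)$ lattices. Call $u$ \emph{bad} if one of them contains a vector $v$ with $0<|v|\le V\xi^{3/4}$. The other $u$ give a total error
\[
\ll B^\eps U^3\xi^{-3/4}=B^{1+\eps}\xi^{1/4}.
\]
If $u$ is bad, write $v=gv_0$ with $v_0$ primitive. Then $n(u,v_0)\ge\ell/g$, so the corresponding point of $X$ has height
\[
\ll U^{3-a}|v|^2/N\ll B\xi^{3/2}\le U^3 .
\]
By \eqref{eq:upper} and Lemma~\ref{lem:thin}, the number of bad $u$ is $\ll B^\eps(B\xi^{3/2}+U^{8/3})$. For each of their lattices, both the sum and its main term are $O(\xi^{-1})$, by \eqref{eq:prim}. So the bad $u$ contribute $\ll B^{1+\eps}(\xi^{1/2}+U^{-1/3})=o(B)$. This proves \eqref{eq:fibres}.

\smallskip
\emph{Step 4: summation over the base.}
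Interchange the sums in \eqref{eq:fibres}. For each $\gamma\in\Gamma(\ell)$, sum $I(z)$ over the $z$ congruent to the image $\bar\gamma\in\PP^m(\ZZ/\ell')$ of $\gamma$, using Lemma~\ref{lem:lattice}. The main terms add up to
\[
I\sum_n\Phi(n/N)\sum_{e\le B^\vartheta}\mu(e)\frac{\#\Gamma(\ell)}{\#Y(\ZZ/\ell')}.
\]
The last fraction is $O(\ell^{-2+\eps})$. Completing the sum over $e$ therefore costs $o(B)$ and gives the main term of \eqref{eq:goal}. It remains to bound the errors.

In Case A the lattice $\Lambda_{\bar\gamma}\subset\ZZ^3$ has $\lambda_1\lambda_2\ge\ell$, and $\ell\ll U$. So $\cE(\Lambda_{\bar\gamma},U)\ll U^2/\ell$, and the total error is $\ll B^{1+\vartheta+\eps}N/U=o(B)$.

In Case B, suppose first that $N\le T^{2-\delta}$. We average over the lattices as in \cite{Dan}. Consider a dyadic range $\ell\asymp M$. A shortest vector of $\Lambda_{\bar\gamma}$ has the form $gt'$, with $t'$ primitive and $|gt'|\ll M^{1/2}$. If $g_0=(g,\ell)$, the root $r$ belonging to $\gamma$ is a root of $F_{t'}$ modulo $\ell/g_0$. This leaves $O(g_0^{1+\eps}\rho_{t'}(\ell/g_0))$ choices for $r$, and $r$ determines $\gamma$ up to $O(1)$ choices. By \eqref{eq:rho}, each vector $gt'$ arises from $O(M^{1+\eps})$ pairs $(\ell,\gamma)$. Hence
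\[
\sum_{\ell\asymp M}\ \sum_{\gamma\in\Gamma(\ell)}\cE(\Lambda_{\bar\gamma},T)\ll M^{\eps}\big(M^2+TM^{3/2}\big).
\]
The reducible $t$, which are absent from \eqref{eq:fibres}, account for $O(T^{2/3}M^{1+\eps})$ triples $(t,\ell,\gamma)$. Each term has weight $O(B^{1+\eps}NT^{-2}M^{-2})$, and $M\gg N$. So the total error is
\[
\ll B^{1+\eps}\big(N/T^2+N^{1/2}/T+T^{-4/3}\big)=o(B).
\]

Finally suppose that $N>T^{2-\delta}$. Let $\varpi_t(n)$ be the analogue of $\varpi(n)$ on the fibre of $Y$ over $t$. Keeping the function $I(t)$ fixed, put
\[
\Sigma_1(N')=N'\sum_{t\text{ irreducible}}I(t)\sum_n\varpi_t(n)\Phi(n/N').
\]
By \eqref{eq:rho}, truncating the M\"obius expansion of $\varpi_t(n)$ at $e\le B^\vartheta$ changes $\Sigma_1(N')$ by $o(BN)$, for any $N'\le N$. Thus \eqref{eq:fibres} says that $\Sigma=\Sigma_1(N)/N+o(B)$. With $N_0=T^{2-\delta}$, the argument just given shows that
\[
\Sigma_1(N_0)=IN_0\sum_n\varpi(n)\Phi(n/N_0)+o(BN).
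\]
The function $b(n)=n^2\varpi_t(n)$ satisfies the hypotheses of Lemma~\ref{lem:sub}, because the probability that $p^j\mid n(y)$ on the fibre is $\rho_t(p^j)/\#\PP^2(\ZZ/p^j)$. That lemma, with the weight $b\mapsto\Phi(b)/b^2$, gives $\Sigma_1(N)=\Sigma_1(N_0)+O(BNT^{-\delta})$. Together with \eqref{eq:euler}, this proves \eqref{eq:goal}.
\end{proof}

\subsection{Points of bounded anticanonical height}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose a splitting $\Pic(X)^\vee_\RR=\RR\oplus\ker\kappa$ with first coordinate $\kappa$. Take $\psi=\chi\otimes\psi_0$, where $\chi\in C_c(\RR)$ and $\psi_0\in C_c(\ker\kappa)$ has integral $1$. Then
\[
\sum_{P\notin\cZ}\varphi(P)\chi\Big(\log\frac{H(P)}B\Big)=\int_{\kappa(\ba)=\log B}\ \sum_{P\notin\cZ}\varphi(P)\psi(\bh(P)-\ba)\,\frac{\mathrm d\ba}{\mathrm d\kappa}.
\]
The heights attached to the generators in Lemma~\ref{lem:cone} are bounded below outside $\cZ$. So the integrand vanishes outside a bounded neighbourhood of a polygon of area $(\log B)^2/8$.

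The part of this neighbourhood that is not $\eta$-generic has area $O(\eta(\log B)^2+\log B)$. By \eqref{eq:upper}, its contribution is
\[
\ll \eta B(\log B)^2+B\log B\Big(1+\int_0^\infty\min(\xi,\cL^{2/3}\xi^{-1/3})\frac{\mathrm d\xi}{\xi}\Big).
\]
The integral is $O(\cL^{1/2})=o(\log B)$. On the generic part we apply Proposition~\ref{prop:box}. Letting $B\to\infty$ and then $\eta\to0$, the sum equals
\[
\Big(\frac18\int\varphi\dd\omega\int\chi(b)e^b\dd b+o(1)\Big)B(\log B)^2 .
\]
By approximation, the same holds when $\chi$ is the indicator function of $(-1,0]$. Summing over the ranges $Be^{-j-1}<H(P)\le Be^{-j}$ proves the formula. By Lemma~\ref{lem:cone}, the constant is Peyre's.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
By equidistribution, Theorem~\ref{thm:main} remains true with $X^\circ(\QQ)$ in place of $X(\QQ)$. There are infinitely many reducible $t$. So we may choose one for which $F_t$ is separable and the fibre $X_t$ meets $X^\circ$. Then $X_t(\QQ)\subset\cZ$.

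The surface $X_t$ is the blow-up of the plane $f_t=0$ in its three points of intersection with $C$, which are not collinear. It is thus a toric del Pezzo surface of degree six. Its Picard number is $4$ if $F_t$ splits completely, and $3$ otherwise. The height $H$ restricts to an anticanonical height on $X_t$, and each curve other than the six lines has $O(B)$ points of height at most $B$. By \cite{BT98}, the set $X_t\cap X^\circ$ contains $\gg B(\log B)^2$ such points, and $\gg B(\log B)^3$ if $F_t$ splits completely. This proves the first assertion.

For the given line, $F_t=t_1(r_0^3-3r_0r_1^2-r_1^3)+t_2r_0r_1(r_0+r_1)$. The roots of these forms (Shanks's simplest cubics) are permuted by $(r_0:r_1)\mapsto(-r_1:r_0+r_1)$. This map has order three and no rational fixed point. So every reducible $F_t$ splits completely, and the second assertion follows.
\end{proof}

\end{document}
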